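\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\s{\sigma}
\def\vs{\varsigma}
\def\l{\lambda}
\def\La{\Lambda}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\G{\mathbb G}
\def\B{\mathcal B}
\def\F{\mathcal F}
\def\T{\mathcal T}
\def\W{\mathcal W}
\def\1{\mathbf 1}

\begin{document}

\title[Differentiating the time constant of first-passage percolation]{Differentiating the time constant of first-passage percolation under changes of direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider first-passage percolation on $\Z^d$, $d\geq 2$, with independent and identically distributed weights that have finite moments and whose smallest value does not percolate. We show that the time constant is continuously differentiable away from the origin. In particular, the limit shape has no corners and is not a polytope.
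\end{abstract}

\maketitle
{\scriptsize\tableofcontents}

\section{Introduction}

Let $d\geq 2$, and let $(\tau_e)$ be independent nonnegative weights with common law $F$ on the nearest-neighbour edges of $\Z^d$. The passage time $T(\gamma)$ of a path $\gamma$ is the sum of the weights along it, and $T(x,y)$ is the infimum of $T(\gamma)$ over the paths from $x$ to $y$. Denote by $a$ the smallest point of the support of $F$ and by $p_c$ the threshold of bond percolation on $\Z^d$. We assume throughout that
\begin{equation}\label{H}
F \text{ has finite moments of all orders and } F(\{a\})<p_c .
\end{equation}
Write $[x]$ for the coordinatewise integer part of $x\in\R^d$. The model is described at large scales by the following objects (\cite{HW,CD,Ke}):
\begin{itemize}
\item the time constant $\mu(x):=\lim_{n\to+\infty}\frac1n\E\,T(0,[nx])$;
\item the limit shape $\B:=\{x\in\R^d:\ \mu(x)\leq 1\}$.
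\end{itemize}
Under (\ref{H}), $\mu$ is a norm that has the symmetries of the lattice. We prove

\begin{theo}\label{main}
Let $d\geq 2$ and let $F$ satisfy (\ref{H}). Then $\mu$ is continuously differentiable on $\R^d\setminus\{0\}$. Equivalently, the boundary of $\B$ is a $C^1$ hypersurface.
\end{theo}

The theorem applies to every continuous law with finite moments, such as the exponential and the uniform laws. It also applies to Bernoulli weights when the edges of weight zero are subcritical. Some condition on the atom at $a$ is needed, since constant weights give a multiple of the $\ell^1$ norm.

Differentiability of the limit shape is a long-standing problem of the subject (see \cite{ADH}), and it is a standing hypothesis in the work of Damron and Hanson on Busemann functions and infinite geodesics (\cite{DH1,DH2}). Auffinger and Damron (\cite{AD}) proved it in the plane at the endpoints of the flat edge created by a large atom at $a$. Bakhtin and Dow (\cite{BD}) proved it for models in continuous space. The closest result is the recent preprint \cite{Op}, which obtains differentiability on $\Z^2$ for Gamma weights, together with strict convexity for exponential weights. To our knowledge, differentiability in all directions was not known for other laws on $\Z^2$, nor for any law satisfying (\ref{H}) when $d\geq 3$.

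By convexity, it is enough to consider a vector $v$ with $v_1=1$ that points to an extreme point of $\B$, and to show that
\[
\mathsf D(\l):=\mu(v+\l e_2)+\mu(v-\l e_2)-2\mu(v)
\]
can be made an arbitrarily small multiple of $\l>0$. Our argument has some resemblance to the differentiation of the linear drift and of the entropy by Mathieu (\cite{Ma}) for random walks, and by Ledrappier and Shu (\cite{LS}) for Brownian motion in negative curvature. In \cite{LS} the perturbation is treated as a small drift, all the perturbed processes are built on one probability space, and they are compared over a time tied to the size of the perturbation. The term due to the change of the Green metric is then discarded, because it is bounded by a relative entropy of smaller order than the perturbation.

In our setting, a drift is added to the geodesic by shearing the lattice by $0$ or $1$ unit across a sparse family of hyperplanes. Shears preserve the law of the weights; their use for limit shapes comes from the continuous models of \cite{BCK,BD}. Let $\s,\s'$ be two independent uniform patterns of shears, let $T_\s$ be the passage time between two distant points after the shears $\s$, and let the density of the hyperplanes be $4\l$. We place checkpoints on the geodesic for $\s$, at distances of order $1/\l$, and let $\T(\s')$ be, roughly, the best time through these checkpoints after the shears $\s'$. Then, up to an error $o(n)$,
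\begin{equation}\label{split}
n\,\mathsf D(\l)\ \leq\ \E\big(\T(\s')-T_\s\big)+\E\big(T_{\s\vee\s'}+T_{\s\wedge\s'}-T_\s-\T(\s')\big)\ =:\ {\bf (I)}+{\bf (II)}.
\end{equation}
The term {\bf (I)} is the cost of resampling the shears while the checkpoints are held fixed. The term {\bf (II)} is the cost of separating the shears that have been added from those that have been removed.

The arguments of \cite{Ma,LS} rest on a central limit theorem and on a bounded defect of additivity, and neither is available here. To analyze {\bf (I)}, we show instead that the relative entropy of $\s$, given the weights and most of the checkpoints, is a small multiple of $\l n$ (Proposition \ref{information}). If it were not, there would be many almost optimal paths, and choosing among them would beat the time constant. The reason is that gains in passage time are arbitrarily cheap in terms of entropy (Proposition \ref{cheap}). This last fact comes from a self-improving inequality, in which the free choice of the positions of rare stretches pays for part of their cost; the idea has a precedent in the rare-stretch argument of Giacomin and Toninelli (\cite{GT}). To analyze {\bf (II)}, we show that at most scales the geodesic has almost no competitors (Proposition \ref{detours}), so that distant shears act on it additively. This uses a modification of the weights in the spirit of van den Berg and Kesten (\cite{BK}).

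Theorem \ref{main} has the following consequence.

\begin{theo}\label{extreme}
Under the hypotheses of Theorem \ref{main}, the limit shape has uncountably many extreme points. In particular, it is not a polytope.
\end{theo}

In the plane, non-polygonal limit shapes were obtained for special classes of laws in \cite{DHo,AD,Op}, and shapes with many sides in \cite{DEP}. Our argument excludes corners but says nothing about flat pieces. It leaves open the following question.

\emph{Is $\B$ strictly convex for every $d\geq2$ and every law satisfying (\ref{H})?}

The paper is organized as follows. Section 2 collects classical estimates and shows that a geodesic in an extreme direction is straight at most places. Section 3 contains the two estimates on the unperturbed model, Propositions \ref{cheap} and \ref{detours}. In Section 4 we construct the sheared lattices and bound the information carried by the checkpoints. The theorems are proved in Section 5.

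\section{Geodesics in an extreme direction}

Until the end of Section 4, we fix $v\in\R^d$ such that $v_1=1$ and $v/\mu(v)$ is an extreme point of $\B$. Constants $c,C$ depend only on $d$, $F$ and $v$, and may change from line to line. We write $|x|$ for the $\ell^1$ norm of a vector and $|\gamma|$ for the number of edges of a path. Paths may repeat edges, which are then counted with multiplicity.

\subsection{Classical estimates}

By subadditivity, $\E\,T(0,x)\geq\mu(x)$ for $x\in\Z^d$. We also use the following published results.

\begin{itemize}
\item[(K)] (\cite[Proposition 5.8]{Ke}) For independent, identically distributed weights that vanish with probability less than $p_c$, there are $c,C>0$ with the following property. The probability that some self-avoiding path from $0$ has at least $k$ edges and passage time less than $ck$ is at most $Ce^{-ck}$.
\item[(A)] (\cite{Ah}) For each $\eta>0$ there are $c_\eta,C_\eta>0$ such that $\P(T(0,u)<\mu(u)-\eta k)\leq C_\eta e^{-c_\eta k}$ whenever $|u|\leq k$.
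\item[(G)] (\cite{Mn}) Let $(\xi_x)_{x\in\Z^d}$ be independent, identically distributed and nonnegative. The maximum of $\sum_{x\in\Gamma}\xi_x$ over the connected sets $\Gamma\ni0$ of $k$ vertices has mean at most $Ck\int_0^\infty\P(\xi_0>t)^{1/d}\,dt$.
\item[(M)] (\cite{Mt}) A law on $\{0,1\}^k$ with relative entropy $D$ with respect to the uniform law can be coupled with the uniform law so that the mean Hamming distance is at most $\sqrt{kD/2}$.
\end{itemize}

Fix $\delta_0>0$ with $F([0,a+2\delta_0])<p_c$, and call an edge \emph{heavy} if its weight exceeds $a+2\delta_0$. Then (K) applies both to the weights and to the indicators of the heavy edges; let $c_0$ be a constant $c$ valid for both. It follows that minimizing paths exist and that
\begin{equation}\label{nondeg}
\mu(v)>a|v|.
\end{equation}
We fix an enumeration of the self-avoiding paths, and let $\pi$ be the first one that realizes $T(0,[nv])$. We call it \emph{the geodesic}, and write $\pi[y,z]$ for its portion between two of its vertices. Its time is bounded by a sum of $Cn$ independent weights. So (K) gives a constant $C_0$ such that, for every $p$,
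\begin{equation}\label{length}
\P(|\pi|\geq k)\leq C_p\,k^{-p}\qquad\text{for all } k\geq C_0n .
\end{equation}

\begin{lem}\label{animals}
Let $\xi_0\geq0$ be a function, with finite moments, of the weights within distance $L\geq1$ of the origin, and let $\xi_x$ be its translates. Then
\[
\limsup_{n\to+\infty}\frac1n\,\E\sum_{x\in\pi}\xi_x\leq CL^d\int_0^\infty\P(\xi_0>t)^{1/d}\,dt .
\]
\end{lem}

\begin{proof}
Split $\Z^d$ into $CL^d$ classes, on each of which the $\xi_x$ are independent. Complete each class to an independent family indexed by $\Z^d$ and apply (G). This bounds the contribution of the event $|\pi|<C_0n$. On the event $|\pi|=k\geq C_0n$, bound the sum by the sum over the ball of radius $k$, and use the Cauchy--Schwarz inequality and (\ref{length}).
\end{proof}

Call a family of events \emph{negligible} if the event of index $L$ depends on the weights within distance $O(L)$ of the origin, and its probability decays faster than any power of $L$. By Lemma \ref{animals}, the expected number of vertices of $\pi$ at which such an event occurs is, for large $n$, at most $n$ times a quantity that decays faster than any power of $L$.

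\subsection{Straight slabs}

The \emph{level} of a vertex $x$ is its first coordinate $x_1$. A path \emph{descends by $D$} inside a range of levels if it visits a level $j$ and later a level $j'\leq j-D$, both in this range. The slab $S(i,w)$ is the set of vertices with level in $[i,i+w]$. Its \emph{interior edges} are those that have both ends in the slab and do not lie in one of its two faces.

Let $0<\e<1$ and $w<i<n-2w$. Let $y$ and $z$ be the first and last vertices of $\pi$ in $S(i,w)$, so that $y_1=i$ and $z_1=i+w$. We say that the slab is \emph{$\e$-straight} if
\begin{itemize}
\item[(a)] $\pi$ does not descend by $\e w$ inside $[i-w,i+2w]$;
\item[(b)] $T(\pi[y,z])\geq(\mu(v)-\e)w$;
\item[(c)] some path in the upper face joins $y+[wv]$ to $z$ in time at most $\e w$.
\end{itemize}
For the other values of $i$, the slab is declared not to be straight. By (a), $\pi[y,z]$ stays within $\e w$ levels of a straight slab.

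Let $\xi_x$ be $1$ plus the total weight of the edges within distance $2$ of $x$. The \emph{load} of the level $i$ is
\[
q_i:=\sum_{x\in\pi,\ x_1=i}\xi_x .
\]

\begin{lem}\label{straight}
\begin{itemize}
\item[i)] For large $n$ we have $\E\sum_iq_i\leq Cn$. Moreover,
\[
\lim_{K\to+\infty}\limsup_{n\to+\infty}\frac1n\,\E\sum_iq_i\1_{\{q_i>K\}}=0 .
\]
\item[ii)] Given $\e>0$, if $w$ is large and then $n$ is large, the expected number of $i\in[0,n]$ for which $S(i,w)$ is not $\e$-straight is at most $\e n$.
\end{itemize}
\end{lem}

\begin{proof}
Cut $\pi$ into consecutive pieces of $k$ edges, the last one possibly shorter, with displacements $u^j$ and times $T_j$. We write $o_k(n)$ for a quantity whose upper limit in $n$, after division by $n$, tends to $0$ as $k\to+\infty$.

Fix $\eta>0$. Consider the event that some self-avoiding path of $k$ edges from $0$, with endpoint $u$, has time less than $\max(\mu(u)-\eta k,c_0k)$. It is negligible by (K) and (A). As $\eta$ is arbitrary, $\E\sum_j(\mu(u^j)-T_j)_+=o_k(n)$, and the pieces with $T_j<c_0k$ contain $o_k(n)$ edges on average. Since $\E\sum_jT_j=n\mu(v)+o(n)$ and $\sum_j\mu(u^j)\geq\mu([nv])$, we obtain
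\[
\E\sum_j|T_j-\mu(u^j)|=o_k(n),\qquad \E\sum_j\mu(u^j)=n\mu(v)+o_k(n).
\]

Next we use extremality. For each $\eta>0$ there is $C_\eta$ such that every finite family of vectors with sum $nv$ satisfies
\[
\sum_j|u^j-(u^j_1)_+v|\leq\eta n+C_\eta\Big(\sum_j\mu(u^j)-n\mu(v)\Big).
\]
Otherwise there would be families for which the left side is at least $\eta n$, while $\sum_j\mu(u^j)/(n\mu(v))\to1$. Give mass $\mu(u^j)/(n\mu(v))$ to the point $u^j/\mu(u^j)$. Every limit of these measures is a probability on $\B$ with barycentre $v/\mu(v)$, hence is the Dirac mass at this point. So the left side is $o(n)$, a contradiction. We conclude that
\begin{equation}\label{errors}
\E\sum_j\mathsf e_j=o_k(n),\qquad\text{where }\ \mathsf e_j:=|u^j-(u^j_1)_+v|+|T_j-\mu(u^j)| .
\end{equation}
Note that $\mathsf e_j\geq (u^j_1)_-$.

i) The first bound is a case of Lemma \ref{animals}. Call a piece \emph{forward} if $u^j_1\geq c_1k$. If $c_1$ is small, a piece with $T_j\geq c_0k$ and $\mathsf e_j\leq c_1k$ is forward. So the pieces that are not forward contain $o_k(n)$ edges on average. Let $B$ be a set of levels, possibly random. A forward piece that meets $B$ advances through at least $c_1k$ unit intervals of levels, all within distance $2k$ of $B$. The sequence of the endpoints of the pieces crosses each unit interval upwards at most once more than downwards, and the total number of downward crossings is at most $\sum_j\mathsf e_j$. Therefore
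\[
\E\,\#\{x\in\pi:\ x_1\in B\}\leq Ck\,\E|B|+o_k(n).
\]
Take $B=\{i:q_i>K\}$, for which $\E|B|\leq Cn/K$. Bound $\xi_x$ by $K_1+\xi_x\1_{\{\xi_x>K_1\}}$ and apply Lemma \ref{animals} to the second term. The result follows on letting $K$, then $k$, then $K_1$ tend to infinity.

ii) Let $\eta$ be small compared with $\e$. Place the mass $\mathsf e_j$ at the level where the $j$-th piece starts. By (\ref{errors}) we can choose $k$ so that, for every $w\geq k/\eta$ and large $n$, the mass in $[i-2w,i+3w]$ exceeds $\eta w$ for at most $\e n/2$ values of $i$ on average. For the other values, the descents inside $[i-w,i+2w]$ are at most $\eta w+2k$, which gives (a). Summing over the complete pieces of $\pi[y,z]$, we get
\[
|z-y-wv|\leq C\eta w,\qquad T(\pi[y,z])\geq(\mu(v)-C\eta)w ,
\]
and hence (b). Finally, join $z$ to $y+[wv]$ by changing the coordinates one after the other. There are polynomially many such paths of at most $C\eta w$ edges from a given vertex, and the event that one of them has time greater than $\e w$ is negligible. A vertex of $\pi$ plays the role of $z$ for at most one $i$. So (c) fails for at most $\e n/4$ further values of $i$ on average, if $w$ is large.
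\end{proof}

\section{Lower deviations and detours}

\subsection{The cost of a fast crossing}

Let $Q_w$ be the set of interior edges of $S(0,w)$ with both ends in $[0,w]\times[-2|v|w,2|v|w]^{d-1}$. We call $y+Q_w$ the \emph{box} at $y$. Let $T^\square_w(y)$ be the passage time from $y$ to $y+[wv]$ using only the edges of this box, and put $T^\square_w:=T^\square_w(0)$.

\begin{prop}\label{cheap}
We have $\limsup_{w\to+\infty}\frac1w\E\,T^\square_w\leq\mu(v)$. For every $\beta>0$ there is $s>0$ such that, for all large $w$,
\[
\P\big(T^\square_w\leq(\mu(v)-s)w\big)\geq e^{-sw/\beta}.
\]
\end{prop}

\begin{proof}
Set
\[
\theta:=\liminf_{r\to+\infty}\ \inf_{n\geq1}\ -\frac1r\ln\P\big(T(0,[nv])\leq n\mu(v)-r\big).
\]
This number is finite. Indeed, by (\ref{nondeg}) we obtain a gain $r=cn$, with probability at least $e^{-Cn}$, by requiring the weights on a shortest lattice path to be close to $a$.

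\emph{Step 1. For every $\theta'>\theta$ there is $s>0$ such that $\P(T^\square_w\leq(\mu(v)-s)w)\geq e^{-\theta'sw}$ for all large $w$.}

Let $\theta<\theta''<\theta'$. There are arbitrarily large $r$, and an integer $k$, such that the event $T(0,[kv])\leq k\mu(v)-r$ has probability at least $e^{-\theta''r}$. At the price of a factor $1/2$, we may require it to be realized by a path inside a fixed bounded region. Translate this event to the points $[jkv]$ for which the translated region lies inside the box. The resulting paths can be joined to each other, to $0$ and to $[wv]$ by deterministic paths in the box, with at most $dw/k+O(1)$ edges in all. With probability at least $1/2$, these have total time at most $Cw/k+O(1)$. All these events are decreasing, so Harris' inequality (\cite{Ha}) gives
\[
\P\big(T^\square_w\leq w\mu(v)-(r-C)w/k+O(1)\big)\geq\tfrac12\big(\tfrac12e^{-\theta''r}\big)^{w/k},
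\]
where $O(1)$ does not depend on $w$. For large $r$, the number $s=(r-C-1)/k$ has the required property. The same concatenation, with expectations in place of probabilities and $k\to+\infty$, proves the first assertion of the proposition.

\emph{Step 2. We have $\theta=0$.}

Suppose that $\theta>0$. Put $\alpha=1/(8d)$, take $s$ from Step 1 with $\theta'=(1+\alpha/4)\theta$, and let $\e=\min(\alpha s/20,1/100)$. Fix a large $w$. Call the box at $y$ \emph{fast} if $T^\square_w(y)\leq(\mu(v)-s)w$, and let $p$ be the probability of this event. With $J:=\theta sw$, Step 1 and the definition of $\theta$ give
\[
e^{-(1+\alpha/4)J}\leq p\leq e^{-J/2}.
\]
Set $U=e^{\alpha J}$. For large $n$, set $N=\lfloor n/(wU)\rfloor$ and $j=\lceil N/(8d)\rceil$. Consider the slabs $S(i,w)$, $0\leq i\leq n$, with $i$ in one residue class modulo $4w$. By Lemma \ref{straight} we can choose the class so that, on average, at most $\e n/(4w)$ of them fail to be $\e$-straight.

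A \emph{chain} is a sequence $y_1,y_2,\dots$ of vertices on the lower faces of distinct slabs of this family, in increasing order of level, such that $\sum_t|y_t-y_{t-1}|\leq C_0n$, where $y_0=0$. The boxes at the points of a chain are disjoint, and we call the chain fast if they are all fast. The number of chains with at most $j$ terms is at most $(Cn/j)^{dj}\leq U^{2dj}$. Since $U^{2d}p\leq e^{-J/4}$, the probability that there is a fast chain with $j$ terms tends to $0$ as $n\to+\infty$.

For a chain $\mathbf y$ with $N$ terms, let $G(\mathbf y)$ be the event that
\begin{itemize}
\item the passage times from $0$ to $y_1$, from $y_t+[wv]$ to $y_{t+1}$ for $t<N$, and from $y_N+[wv]$ to $[nv]$, computed without the edges of the boxes of $\mathbf y$, add up to at most $n\mu(v)-N(\mu(v)-3\e)w$;
\item no fast chain with $j$ terms has all its boxes disjoint from those of $\mathbf y$.
\end{itemize}
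This event does not depend on the weights in the boxes of $\mathbf y$.

With probability at least $1/2$, the following hold together: $|\pi|\leq C_0n$, $T(\pi)\leq n\mu(v)+\e wN$, at least $n/(8w)$ slabs of the family are straight, and there is no fast chain with $j$ terms. In that case choose any $N$ straight slabs, and let $\mathbf y$ be the sequence of the first vertices of $\pi$ in them. Remove from $\pi$ the $N$ disjoint portions $\pi[y,z]$ and add the paths given by (c). By (b), this shows that $G(\mathbf y)$ occurs. There are at least $(U/8)^N$ such choices, so
\begin{equation}\label{first-moment}
\sum_{\mathbf y}\P\big(G(\mathbf y)\cap\{\mathbf y\text{ is fast}\}\big)=p^N\sum_{\mathbf y}\P(G(\mathbf y))\geq\tfrac12\,p^N(U/8)^N .
\end{equation}

Each event on the left of (\ref{first-moment}) implies $T(0,[nv])\leq n\mu(v)-N(s-3\e)w$. Suppose that the event of index $\mathbf y$ occurs, and let $\mathbf y'$ be another fast chain with $N$ terms. Fewer than $j$ boxes of $\mathbf y'$ are disjoint from those of $\mathbf y$, and each of the others meets the box of $\mathbf y$ in its own slab. So there are at most $(Cw)^{dN}U^{2dj}\leq U^{N/3}$ possibilities for $\mathbf y'$. No configuration is therefore counted more than $U^{N/3}$ times in (\ref{first-moment}), and
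\[
\P\big(T(0,[nv])\leq n\mu(v)-N(s-3\e)w\big)\geq p^NU^{N/2}\geq e^{-(1-\alpha/4)\theta swN}.
\]
Letting $n\to+\infty$, we find $\theta\leq(1-\alpha/4)\,\theta s/(s-3\e)<\theta$, which is absurd. So $\theta=0$, and Step 1 with $\theta'=1/\beta$ completes the proof.
\end{proof}

\subsection{Detours with small excess}

A \emph{detour} is a path that has both ends on $\pi$ and no edge in common with $\pi$. Its \emph{span} is the portion of $\pi$ between its ends. Its \emph{excess} is its passage time minus that of its span, a nonnegative number.

\begin{prop}\label{detours}
Let $r,\e>0$ and $A>1$. There are arbitrarily large integers $\La$ with the following property. For infinitely many $n$, the expected number of edges of $\pi$ that lie in the span of a detour with excess at most $r$, and with span of length in $[\La/3,A\La]$, is at most $\e n$.
\end{prop}

\begin{proof}
Choose $b$ such that every interval $[\La/3,A\La]$ is covered by $b$ consecutive intervals $[2^j,2^{j+1})$. A \emph{window} is a sequence of $K$ consecutive edges of $\pi$, and it is \emph{poor} if it has fewer than $c_0K$ heavy edges. By (K) and Lemma \ref{animals}, we can fix $K$ such that $c_0K\delta_0>r$ and, for large $n$, the expected number of poor windows is at most $\e n/(8b)$.

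Number the edges of $\pi$. Let $\mathcal E_{e,j}$ be the event that the $e$-th edge lies in the span of a detour with excess at most $r$ and span of length in $[2^j,2^{j+1})$. Let $j^*(e)$ be the largest $j$ for which it occurs, if there is one. For $2^j\geq K$, consider the two windows with indices $e\pm(2^{j+1}+i)$, $0\leq i<K$. Let $\mathcal H_{e,j}$ be the event that both exist and neither is poor.

Fix a path $\gamma$ in which these two windows exist. In each window, replace every heavy weight by an independent sample of $F$ conditioned on $[a,a+\delta_0]$. This operation sends $\P$ to a law with density at most $C^K$ with respect to $\P$. Apply it to a configuration in $\{\pi=\gamma\}\cap\mathcal E_{e,j}\cap\mathcal H_{e,j}$.
\begin{itemize}
\item The time of $\gamma$ decreases at least as much as that of any other self-avoiding path. So the geodesic is still $\gamma$.
\item The span of a detour that realizes $\mathcal E_{e,j}$ avoids both windows. So $\mathcal E_{e,j}$ still occurs.
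\item A span of length at least $2^{j+3}$ that contains the $e$-th edge contains one of the windows. So every detour with such a span now has excess greater than $r$.
\end{itemize}
It follows that
\[
\P\big(\{\pi=\gamma\}\cap\mathcal E_{e,j}\cap\mathcal H_{e,j}\big)\leq C^K\,\P\big(\pi=\gamma,\ j\leq j^*(e)\leq j+2\big).
\]
Summing over $j$, $e\leq|\gamma|$ and $\gamma$, we obtain
\begin{equation}\label{summable}
\sum_{j:\,2^j\geq K}\E\,\#\{e:\ \mathcal E_{e,j}\cap\mathcal H_{e,j}\}\leq3C^K\,\E|\pi|\leq C'n ,
\end{equation}
where $C'$ depends on $K$ but not on $n$. For each $j$, the expected number of $e\leq|\pi|$ for which $\mathcal H_{e,j}$ fails is at most $\e n/(4b)+O(2^j)$.

Now take more than $2C'/\e$ values of $\La$, as large as we please, whose groups of $b$ indices $j$ are disjoint. For each large $n$, one of the groups contributes at most $\e n/2$ to (\ref{summable}). The same group does so for infinitely many $n$.
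\end{proof}

\section{Random shears}

\subsection{Construction of the sheared lattices}

Let $w$, $M$ and $\La>3w$ be positive integers. Put $\ell=(M+1)\La$ and $N=\lfloor n/\ell\rfloor-4$. Let $i_0$ be uniform on $\{0,\dots,\ell-1\}$ and independent of the weights $\tau$, and set $l_t=i_0+t\ell$. For $1\leq t\leq N$, the \emph{marked levels of the block $t$} are
\[
l_t+k\La,\qquad 1\leq k\leq M .
\]
A \emph{pattern} $\vs\in\{0,1\}^{MN}$ assigns a value $\vs_i$ to each marked level $i$. We write $|\vs|$ for the sum of these values.

The weighted graph $\G_\vs$ is obtained from $\Z^d$ as follows. For every vertex $x$ at a marked level $i$, the edge from $x$ to $x+e_1$ is redirected so that it joins $x$ to $x+e_1+\vs_ie_2$, and it keeps its weight. Nothing else is changed. Thus all the graphs $\G_\vs$ have the same vertices and use the same weights, and $\G_0=\Z^d$. The map
\[
\Phi_\vs(x):=x-\Big(\sum_{i<x_1}\vs_i\Big)e_2
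\]
is an isomorphism from $\G_\vs$ to $\Z^d$ that preserves levels. It carries $\tau$ to a family $\tau^\vs$ of independent weights with law $F$. We write $T_\vs(x,y)$ for the passage time in $\G_\vs$.

Call $\{x+e_1,x+e_1+e_2\}$ the \emph{adapter} of the redirected edge that starts at $x$. A path in $\G_\vs$ can be \emph{converted} into a path in $\G_{\vs'}$ with the same ends: each time it uses a redirected edge at a level where the patterns differ, insert the adapter. The \emph{toll} of a path at the marked level $i$ is the sum of the weights of the adapters of the redirected edges that it uses at this level. Conversion does not change the tolls or the descents of a path. It increases the passage time by the sum of the tolls at the levels where the patterns differ.

Now let $\s$ be a uniform pattern, independent of $(i_0,\tau)$. Then $\tau^\s$ is independent of $(i_0,\s)$. From now on, $\pi$ denotes the path in $\G_\s$ whose image by $\Phi_\s$ is the geodesic from $0$ to $[nv]$ for the weights $\tau^\s$. It ends at
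\[
x_*:=[nv]+|\s|e_2 .
\]
Loads, straight slabs and detours refer to this image, so the results of Sections 2 and 3 apply. The toll of $\pi$ at a marked level $i$ is at most $q_i$. For nonnegative functions $f_i$ of $\tau^\s$, independence of $i_0$ gives
\begin{equation}\label{average}
\E\sum_{t\leq N+1}f_{l_t}\leq\frac1\ell\,\E\sum_{0\leq i\leq n}f_i,\qquad \E\sum_{i\text{ marked}}f_i\leq\frac M\ell\,\E\sum_{0\leq i\leq n}f_i .
\end{equation}
Combine this with Lemma \ref{straight} i) and the inequality $q_i\leq K+q_i\1_{\{q_i>K\}}$. We obtain a function $\omega$, independent of $w,M,\La$, with $\omega(\delta)\to0$ as $\delta\to0$ and the following property. For large $n$ and every random set $B$ of marked levels,
\begin{equation}\label{UI}
\E|B|\leq\delta MN\quad\Longrightarrow\quad\E\sum_{i\in B}q_i\leq\omega(\delta)MN .
\end{equation}

\subsection{The information carried by the checkpoints}

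For $1\leq t\leq N+1$, the \emph{checkpoint} $y_t$ is the first vertex of $\pi$ at level $l_t$. We write $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information.

\begin{prop}\label{information}
For every $\delta\in(0,1)$ there are integers $w$ and $M\geq1/\delta$ such that the following holds for all $\La>3w$ and all large $n$. On an extension of the probability space there is a random variable $Z$ such that
\begin{itemize}
\item[i)] $I(\s;Z\mid i_0,\tau)\leq\delta^2MN$;
\item[ii)] $Z$ determines a set $\mathcal R\subset\{1,\dots,N+1\}$ and the checkpoints $y_t$ for $t\in\mathcal R$, and the complement of $\mathcal R$ has expected size at most $C\delta N$.
\end{itemize}
\end{prop}

We reveal the checkpoints that are predictable. At the others, we resample a slab so that the unknown checkpoint falls on a fast box. The coupling that does this, by selection from a random list, is a form of the soft covering argument of information theory (\cite{Wy}).

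\begin{proof}
Put $\beta=10\delta^{-3}$, and take $s$ from Proposition \ref{cheap} applied with $2\beta$. Let $\e\leq\delta\min(1,s)$ be small, to be fixed below, and let $w$ be large. Set
\[
m=\lceil e^{sw/\beta}\rceil,\qquad M=\lceil\delta sw\rceil .
\]
By Proposition \ref{cheap}, independent copies $T^{1},\dots,T^{m}$ of $T^\square_w$ satisfy
\begin{equation}\label{min}
\E\,T^{1}\leq(\mu(v)+\e)w,\qquad \E\min_{k\leq m}T^{k}\leq(\mu(v)-s/2)w .
\end{equation}

\emph{Step 1. A coupling.} Let $\nu$ be a law on the lower face of a slab of width $w$. Draw $y^1,\dots,y^m$ independently from $\nu$ and, independently, a family $W$ of independent weights with law $F$ on the interior edges of the slab. If the boxes at $y^1,\dots,y^m$ are disjoint, let $\kappa$ be an index that minimizes $T^\square_w(y^k)$ for the weights $W$, with ties broken uniformly. Otherwise let $\kappa$ be an independent uniform index.

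Given the list, $\kappa$ is uniform. So $y:=y^\kappa$ has law $\nu$. Since $W$ is independent of the list, $I(y;W)\leq\ln m$. The boxes fail to be disjoint with probability at most $m^2(Cw)^d\max_x\nu(x)$. By (\ref{min}), the mean of $T^\square_w(y)$ is at most $(\mu(v)-s/2)w$ given that they are disjoint, and at most $(\mu(v)+\e)w$ given that they are not.

\emph{Step 2. Construction of $Z$.} For $t=1,\dots,N+1$ in turn, we define new weights $W_t$ on the interior edges of $S(l_t,w)$ and a variable $Z_t$. Let $\F_t$ be generated by $i_0,\tau,Z_1,\dots,Z_{t-1}$. We distinguish three cases.
\begin{itemize}
\item[(1)] The value taken by $y_t$ has probability at least $m^{-3}$ given $\F_t$. We draw $W_t$ independently, and $Z_t$ records the case, $y_t$ and $W_t$.
\item[(2)] We are not in case (1), and $S(l_t,w)$ is $\e$-straight. Let $\nu$ be the law of $y_t$ given $\F_t$ and given that this case occurs. We draw $W_t$ from the conditional law of $W$ given $y=y_t$ in the coupling of Step 1, and $Z_t$ records the case and $W_t$.
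\item[(3)] In the remaining case we draw $W_t$ independently, and $Z_t$ records the case and $W_t$.
\end{itemize}
Let $Z=(Z_t)$, and let $\mathcal R$ be the set of $t$ in case (1).

Given $\F_t$, the checkpoint takes at most $m^3$ values in case (1). In case (2), $W_t$ depends on $\s$ only through $y_t$. Hence, for large $w$,
\[
I(\s;Z_t\mid\F_t)\leq\ln3+3\ln m\leq4sw/\beta\leq\delta^2M/2 ,
\]
and i) follows from the chain rule.

\emph{Step 3. Case (2) is rare.} Given $\F_t$ and the case, $W_t$ is a family of independent weights with law $F$. So the $W_t$ are independent of each other and of $\tau$, given $i_0$. Let $\widetilde\tau$ be obtained from $\tau$ by substituting the $W_t$ in their slabs. Its passage times $\widetilde T$ on $\Z^d$ satisfy
\begin{equation}\label{same}
\E\,\widetilde T(0,[nv])=\E\,T(\pi).
\end{equation}

We bound the left side by building a path. Start from $\pi$. In each straight slab $S(l_t,w)$, replace the portion $\pi[y_t,z]$ by the best crossing of the box at $y_t$ for the weights $W_t$, followed by the path given by (c). As $\La>3w$, these portions are disjoint and stay away from the marked levels and from the other slabs. Convert the result into a path in $\G_0$, and join $x_*$ to $[nv]$ by a segment parallel to $e_2$. The increase in expected time, compared with $T(\pi)$, has three parts.

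First, the conversion and the final segment cost at most $CMN$, by (\ref{average}) and Lemma \ref{straight} i).

Second, in a slab that is not straight, each interior edge of $\pi$ receives an independent new weight. By (\ref{average}) and Lemma \ref{straight}, for any $K$ the expected number of such edges is at most
\[
\frac{w+1}{\ell}\Big(K\e n+\E\sum_iq_i\1_{\{q_i>K\}}\Big).
\]
We choose $K$, and then $\e$, so that their expected cost is at most $\delta swN$ for large $n$. This choice of $\e$ does not depend on $w$ or $\La$.

Third, a straight slab changes the time by at most $T^\square_w(y_t)-(\mu(v)-2\e)w$, where the box has the weights $W_t$. The mean of this quantity is at most $3\e w$ in case (1), and also in case (2) when the boxes of the list are not disjoint. It is at most $(2\e-s/2)w$ in case (2) when they are disjoint. In case (2), the atoms of $\nu$ are at most $m^{-3}/\P(\text{case (2)}\mid\F_t)$. So the probability of being in case (2) with boxes that are not disjoint is at most $(Cw)^d/m$, which is less than $\delta$ for large $w$.

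Let $N_2$ be the number of $t$ in case (2). Since $M\leq2\delta sw$ and $\e\leq\delta s$, these estimates and (\ref{same}) give
\[
0\leq C\delta swN-\frac{sw}2\,\E N_2 .
\]
Thus $\E N_2\leq C\delta N$. By (\ref{average}) and Lemma \ref{straight} ii), case (3) occurs at most $2\e N$ times on average. This proves ii).
\end{proof}

\section{Proof of the main theorems}

We first prove the following statement for the vector $v$ of the previous sections.

\begin{theo}\label{second-difference}
Let $v_1=1$ and let $v/\mu(v)$ be an extreme point of $\B$. Then $\inf_{\l>0}\mathsf D(\l)/\l=0$.
\end{theo}

\begin{proof}
Fix $\delta\in(0,1)$, and take $w$, $M$ and $Z$ from Proposition \ref{information}. Put $r=2M/\delta+1$. Choose a large $\La$ from Proposition \ref{detours}, applied with this $r$, with $A=(M+1)/\delta$ and with $\e=\delta/(M+1)$. We let $n$ tend to infinity along the corresponding infinite set.

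\emph{Good blocks.} Let $\pi_t=\pi[y_t,y_{t+1}]$. Let $\widehat\pi_t$ be the portion of $\pi$ between its first visits to the levels $l_t-\La$ and $l_{t+1}+\La$. Each edge belongs to at most two of the $\widehat\pi_t$. The block $t$ is \emph{good} if
\begin{itemize}
\item[(G1)] $t$ and $t+1$ belong to $\mathcal R$;
\item[(G2)] $\pi$ does not descend by $\La/10$ inside $[l_t-\ell,l_t+2\ell]$;
\item[(G3)] the loads of the marked levels of the block add up to at most $M/\delta$, and $|\widehat\pi_t|\leq\ell/\delta$;
\item[(G4)] no detour with excess at most $r$ has both ends on $\widehat\pi_t$ and a span of at least $\La/3$ edges.
\end{itemize}
The expected number of blocks that are not good is at most $C\delta N$. For (G1), this is Proposition \ref{information}. For (G2), use (\ref{average}) and Lemma \ref{straight} ii) for slabs of width $\ell$, with parameter $\min(\delta,1/(10(M+1)))$; this is allowed because $\La$ is large. For (G3), use Markov's inequality. Finally, if (G3) holds and (G4) fails, then $\widehat\pi_t$ contains at least $\La/3$ of the edges counted in Proposition \ref{detours}. There are at most $6\delta n/\ell$ such blocks on average.

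For a pattern $\vs$, let $\W_t(\vs)$ be the set of paths in $\G_\vs$ from $y_t$ to $y_{t+1}$ that never descend by $\La/10$ and whose total toll is at most $M/\delta$. These paths stay strictly between the levels $l_t-\La/10$ and $l_{t+1}+\La/10$. So the only marked levels they cross are those of the block $t$. Conversion maps $\W_t(\vs)$ into $\W_t(\vs')$, and $\pi_t\in\W_t(\s)$ when the block is good. For a good block, let $\T_t(\vs)$ be the infimum of the passage times in $\W_t(\vs)$. By converting $\pi_t$, we get
\begin{equation}\label{convert}
\T_t(\vs)-T(\pi_t)\leq\sum_{i\text{ marked in block }t,\ \vs_i\neq\s_i}q_i\ \leq\ M/\delta .
\end{equation}
Let $\s'$ be a uniform pattern, independent of everything else. We define the terms in (\ref{split}) by taking all passage times between $0$ and $x_*$, so that $T_\s=T(\pi)$, and by setting
\[
\T(\s'):=T(\pi)+\sum_{t\text{ good}}\big(\T_t(\s')-T(\pi_t)\big).
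\]

\emph{The term {\bf (I)}.} Let $Z'$ consist of $Z$ and the set of good blocks. As $M\geq1/\delta$,
\[
I(\s;Z'\mid i_0,\tau)\leq\delta^2MN+N\ln2\leq2\delta MN .
\]
The left side is the mean relative entropy, with respect to the uniform law, of the law of $\s$ given $(i_0,\tau,Z')$. Apply (M) conditionally, and then Jensen's inequality. We obtain a uniform pattern $\widetilde\s$, independent of $(i_0,\tau,Z')$, that differs from $\s$ at no more than $\sqrt\delta MN$ levels on average.

By (G1), the function $\vs\mapsto\sum_{t\text{ good}}\T_t(\vs)$ is determined by $(i_0,\tau,Z')$. It therefore has the same expectation at $\s'$ and at $\widetilde\s$. So (\ref{convert}) and (\ref{UI}) give
\begin{equation}\label{term-I}
{\bf (I)}=\E\sum_{t\text{ good}}\big(\T_t(\widetilde\s)-T(\pi_t)\big)\leq\omega(\sqrt\delta)\,MN .
\end{equation}

\emph{The term {\bf (II)}.} Let $t$ be a good block, with marked levels $i_k=l_t+k\La$. Choose $\gamma'\in\W_t(\s')$ with $T(\gamma')\leq\T_t(\s')+1$, and let $\gamma$ be its conversion into a path in $\G_\s$. By (\ref{convert}) and the bound on the tolls,
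\[
T(\gamma)\leq T(\pi_t)+r .
\]

We claim that, for $1\leq k<M$, the path $\gamma$ meets $\pi$ at a vertex $p_k$ whose level lies in $[i_k+\La/3,i_k+2\La/3]$. Cut $\gamma$ at its successive visits to $\pi$. The time of each part is at least the passage time in $\G_\s$ between its ends, and these passage times add up to at least $T(\pi_t)$. So each part is either an edge of $\pi$ or a detour with excess at most $r$. By (G2), the ends of all the parts lie on $\widehat\pi_t$. If the claim failed, some part would go from below this range of levels to above it. It would be a detour with a span of at least $\La/3$ edges, contrary to (G4).

Conversion adds vertices only at the levels $i_k+1$, so the $p_k$ also lie on $\gamma'$. Put $p_0=y_t$ and $p_M=y_{t+1}$. Neither $\gamma'$ nor $\pi$ descends by $\La/10$ in this block. Hence $p_0,\dots,p_M$ occur in this order on both $\gamma'$ and $\pi_t$, and the only marked level that either path crosses between $p_{k-1}$ and $p_k$ is $i_k$. Set
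\[
\Delta_k:=T(\gamma'[p_{k-1},p_k])-T(\pi[p_{k-1},p_k]),\qquad\text{so that}\qquad\sum_{k=1}^M\Delta_k\leq\T_t(\s')-T(\pi_t)+1 .
\]
If $\s'_{i_k}=\s_{i_k}$, then $\gamma'[p_{k-1},p_k]$ is a path in $\G_\s$, and so $\Delta_k\geq0$.

We now build two paths from $0$ to $x_*$. For the first, start from $\pi$. In each good block, substitute $\gamma'[p_{k-1},p_k]$ for $\pi[p_{k-1},p_k]$ whenever $\s'_{i_k}>\s_{i_k}$. By (G2), $\pi$ crosses the marked levels of a good block $t$ only along $\pi_t$. So we obtain a path in $\G_{\s\vee\s'}$ once we insert the adapters at the marked levels of the other blocks where $\s'_i>\s_i$. The second path, in $\G_{\s\wedge\s'}$, is built in the same way with the inequalities reversed. Adding their passage times, we find
\[
T_{\s\vee\s'}+T_{\s\wedge\s'}\leq2T(\pi)+\sum_{t\text{ good}}\big(\T_t(\s')-T(\pi_t)+1\big)+\sum_{i\in B}q_i ,
\]
where $B$ is the set of marked levels of the blocks that are not good. Since $\E|B|\leq C\delta MN$ and $N\leq\delta MN$, it follows from (\ref{UI}) that
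\begin{equation}\label{term-II}
{\bf (II)}\leq\big(\delta+\omega(C\delta)\big)MN .
\end{equation}

\emph{Conclusion.} Given $(i_0,\s,\s')$, the weights are independent with law $F$. For $\vs=\s\vee\s'$ or $\vs=\s\wedge\s'$, the conditional mean of $T_\vs(0,x_*)$ is therefore at least
\[
\mu(\Phi_\vs(x_*))=\mu\big([nv]+(|\s|-|\vs|)e_2\big).
\]
The mean of $|\s|-|\vs|$ is $-MN/4$ in the first case and $MN/4$ in the second. By Jensen's inequality,
\[
\mu\big([nv]-\tfrac{MN}4e_2\big)+\mu\big([nv]+\tfrac{MN}4e_2\big)-2\,\E\,T(0,[nv])\leq{\bf (I)}+{\bf (II)} .
\]
Put $\l=M/(4\ell)$. Divide by $n$, let $n\to+\infty$, and use (\ref{term-I}) and (\ref{term-II}). This gives
\[
\mathsf D(\l)\leq4\l\big(\omega(\sqrt\delta)+\delta+\omega(C\delta)\big),
\]
and the factor in parentheses tends to $0$ with $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider first an extreme point of $\B$. By the symmetries of the lattice, we may assume that it is $v/\mu(v)$ with $v_1=1$. By convexity, the difference between the right and left derivatives of $\mu$ at $v$ in the direction $e_2$ is at most $\mathsf D(\l)/\l$ for every $\l>0$. So it vanishes, by Theorem \ref{second-difference}. The same proof applies to $e_3,\dots,e_d$. Hence all the subgradients $\phi$ of $\mu$ at $v$ have the same coordinates $\phi_2,\dots,\phi_d$. They also satisfy $\langle\phi,v\rangle=\mu(v)$, which determines $\phi_1$. Thus $\mu$ has a unique subgradient at every extreme point of $\B$.

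Any boundary point $x$ of $\B$ is a convex combination, with positive coefficients, of finitely many extreme points. A subgradient $\phi$ at $x$ satisfies $\langle\phi,\cdot\rangle\leq1$ on $\B$, with equality at $x$. Equality then holds at each of these extreme points, so $\phi$ is a subgradient there, and it is unique. By homogeneity, $\mu$ is differentiable on $\R^d\setminus\{0\}$. A convex function that is differentiable on an open set is continuously differentiable there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extreme}]
For each unit vector $\phi$, the linear form $\langle\phi,\cdot\rangle$ attains its maximum over $\B$ at an extreme point. By Theorem \ref{main}, a boundary point has only one outer unit normal. So distinct unit vectors give distinct extreme points.
\end{proof}

\end{document}
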